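\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\CA}{\mathcal A}
\newcommand{\CE}{\mathcal E}
\newcommand{\CM}{\mathcal M}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\sub}{\subseteq}
\newcommand{\ot}{\otimes}
\newcommand{\eps}{\varepsilon}
\newcommand{\Gaff}{G_{\mathrm{aff}}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\hd}{hd}
\DeclareMathOperator{\tr}{tr}

\title{Regular $R$-matrices with the difference property}
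\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine which functions are needed to write down the regular solutions of the quantum Yang--Baxter equation with the difference property, for matrices of any size and any number of spectral parameters. We prove that every such solution comes from a commutative algebraic group whose abelian quotient is isogenous to a product of elliptic curves. Thus simple abelian varieties of dimension at least two never occur. We also show that the singularities form finitely many translates of subgroups. Finally, we prove that the ratios of the entries of all these solutions generate exactly the field generated by linear forms, exponentials, $\wp$, $\wp'$, $\zeta$ and the quotients $\sigma(u+c)/\sigma(u)$. This is a quantum counterpart of the trichotomy of Belavin and Drinfeld.
\end{abstract}
\maketitle

\section{Introduction}
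The quantum Yang--Baxter equation
\begin{equation}\label{YB}
R_{12}(u)R_{13}(u+v)R_{23}(v)=R_{23}(v)R_{13}(u+v)R_{12}(u)
\end{equation}
goes back to C.N.\,Yang \cite{Yang} and R.J.\,Baxter \cite{Baxter}. Here $R$ takes values in $\End(V\ot V)$, and the additive form of the arguments is known as the difference property. A solution is \emph{regular} if $R(0)$ is the flip $P$ of the two factors. This is the standard condition under which $R$ produces a spin chain with nearest neighbour interaction (see \cite{KS}). Some condition is necessary, since every diagonal matrix function satisfies \eqref{YB}.

The familiar regular solutions are rational, trigonometric or elliptic. Theta functions of several variables were proposed early on as a further source (see \cite{Cherednik,Chudnovsky}). Curves of higher genus did appear with the chiral Potts model \cite{Potts}, but that model lacks the difference property, and it is a long-standing expectation that this property allows only functions of genus at most one. It is not enough to observe that curves of higher genus carry no group law. Even with one spectral parameter, the values of $R$ could wind densely around an abelian variety of large dimension.

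For non-degenerate solutions of the \emph{classical} Yang--Baxter equation in a simple Lie algebra, the question was settled in 1982 by A.A.\,Belavin and V.G.\,Drinfeld \cite{BD}: the poles form a discrete subgroup of $\C$, and up to equivalence the solution is rational, trigonometric or elliptic. For \eqref{YB}, the case $\dim V=2$ was studied by I.M.\,Krichever \cite{Krichever}, and its regular solutions have been listed in \cite{LPR,CL}. J.-M.\,Maillard \cite{Maillard} restricted the possible parameter varieties by means of their automorphisms, an argument which leaves room for all abelian varieties. We know of no earlier answer for general $V$.

We answer the question for every $V$, with no assumption of symmetry or of a classical limit. We first attach to each regular solution a commutative algebraic group on which it becomes rational (Proposition\,\ref{group}). We then prove that every component of its singular divisor is a coset of a subgroup (Theorem\,\ref{cosets}). It follows that the abelian quotient of the group is isogenous to a product of elliptic curves, and that, up to a scalar factor, the entries of $R$ are rational expressions in
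\[
x,\quad e^{x},\quad \wp(x),\quad \wp'(x),\quad \zeta(x),\quad \sigma(x+c)/\sigma(x),
\]
for finitely many lattices, constants $c$ and linear forms $x$ in the spectral parameters (Theorem\,\ref{main}). Conversely, all these functions are obtained from regular solutions (Theorem\,\ref{converse}). So the expectation on the genus is correct. The literal analogue of the classical trichotomy is not: already for $\dim V=4$ there is a solution which is not a rational expression in rational, exponential and elliptic functions (Corollary\,\ref{notrich}). We do not attempt to list the solutions themselves.

Our starting point is the method by which E.\,Baro, J.\,de Vicente and M.\,Otero \cite[\S5]{BDO} pass from a chart with an algebraic addition theorem to an algebraic group. One takes the Zariski closure of the image, applies Weil's theorem on pre-groups, and extends the resulting local homomorphism. Regularity makes \eqref{YB} an addition theorem to which this method applies. The reading of the Yang--Baxter equation as a composition law can be found in \cite{Krichever,Naprienko}, and Belavin and Drinfeld also begin with an addition theorem. Their next step uses residues and the simplicity of the Lie algebra, for which we need a substitute. For that purpose Section\,\ref{smod} adapts, with proofs, arguments of S.-J.\,Kang, M.\,Kashiwara, M.\,Kim and S.-j.\,Oh \cite{KKKO1,KKKO2} on heads of tensor products. The main new step is the comparison of four tensor factors in the proof of Theorem\,\ref{cosets}. The examples in Theorem\,\ref{converse} are modelled on elliptic face models of free fermion type (compare \cite{Okado}) and on elliptic weight functions (compare \cite{FTV}), arranged so that the dynamical shift cancels.

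\smallskip

\emph{Varieties and algebraic groups are complex, and $V$ is a nonzero finite-dimensional complex vector space. A statement holds for a general point if it holds on a dense Zariski open set. Commutative groups are written additively.}

\section{Regular solutions and algebraic groups}\label{sgroup}
For $X\in\End(V\ot V)$ we write $X_1:=X\ot1$ and $X_2:=1\ot X$, which act on $V^{\ot3}$. In terms of $S:=PR$, equation \eqref{YB} and regularity read
\begin{equation}\label{braid}
S_1(u)S_2(u+v)S_1(v)=S_2(v)S_1(u+v)S_2(u),\qquad S(0)=1.
\end{equation}
From now on, a \emph{regular solution} is a germ at $0\in\C^d$ of a holomorphic map $S$ into $\End(V\ot V)$ which satisfies \eqref{braid}. Its \emph{field of weights} $F(S)$ is the field generated over $\C$ by the ratios of its nonzero entries.

Let $\tau(X):=\tr(X)/\dim(V\ot V)$. Dividing $S$ by $\tau(S)$ affects neither \eqref{braid} nor $F(S)$. We call $S$ \emph{normalised} if $\tau(S)=1$, and in that case its entries generate $F(S)$.

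\begin{lemma}\label{AAT}
Let $S$ be a normalised regular solution.\\
$(1)$ $S(u)S(-u)$ is a scalar matrix.\\
$(2)$ There is a rational map $\mu:\End(V\ot V)^2\dashrightarrow\End(V\ot V)$, defined at $(1,1)$, such that $S(u+v)=\mu(S(u),S(v))$ for all small $u,v$.
\end{lemma}
\begin{proof}
If $X_1=X'_2$ then $X$ commutes with $\End(V)\ot1$ and $X'$ commutes with $1\ot\End(V)$. Hence, if both $X_1=X'_2$ and $X'_1=X_2$, then $X$ is scalar. Setting $v=-u$ in \eqref{braid}, and then changing the sign of $u$, we see that this applies to $X=S(u)S(-u)$ and $X'=S(-u)S(u)$. This proves (1).

For $A,B\in\End(V\ot V)$ consider the linear map
\[
\Psi_{A,B}:\End(V\ot V)\to\End(V^{\ot3}):X\mapsto A_1X_2B_1-B_2X_1A_2 .
\]
By the first paragraph, the kernel of $\Psi_{1,1}$ consists of the scalars. So we can select coordinates of the equation $\Psi_{A,B}(X)=0$ which, together with $\tau(X)=1$, form a square linear system in $X$ that is invertible at $(A,B)=(1,1)$. Let $\mu(A,B)$ be its solution, given by Cramer's rule. By \eqref{braid}, $S(u+v)$ solves the system for $(A,B)=(S(u),S(v))$.
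\end{proof}

\begin{fact}[\cite{Weil}]\label{Weil}
Let $X$ be an irreducible variety and $\mu:X\times X\dashrightarrow X$ a rational map. Suppose that $(x,y)\mapsto(x,\mu(x,y))$ and $(x,y)\mapsto(\mu(x,y),y)$ are birational and that $\mu$ is associative. Then there is a birational map from $X$ to a connected algebraic group which carries $\mu$ to the group law.
\end{fact}

Let $G$ be a connected commutative algebraic group. A \emph{rational solution on $G$} is a rational map $\rho:G\dashrightarrow\End(V\ot V)$ which is defined at $0$ and satisfies \eqref{braid}. Then $\rho(z)$ is invertible for general $z$, and we denote by $[\rho]:G\dashrightarrow\PGL(V\ot V)$ the induced map.

The next proof follows the pattern of the last theorem of \cite{BDO}. Note that here $\dim G$ may exceed $d$.

\begin{proposition}\label{group}
Let $S$ be a normalised regular solution. There are a connected commutative algebraic group $G$, a holomorphic homomorphism $\eps:\C^d\to G$ with Zariski dense image, and a rational solution $\rho$ on $G$ such that $S=\rho\circ\eps$. Moreover, $F(S)=\eps^*\C(G)$ and $[\rho]$ is injective on a dense Zariski open set.
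\end{proposition}
\begin{proof}
Let $U$ be a small ball about $0$ and let $X$ be the Zariski closure of $S(U)$. By the identity principle, $X$ is irreducible and $S(U')$ is Zariski dense in it for every nonempty open $U'\sub U$. Put $\iota(x):=x^{-1}/\tau(x^{-1})$, so that $S(-u)=\iota(S(u))$ by Lemma\,\ref{AAT}(1). By density, $\mu$ and $\iota$ restrict to rational maps $X\times X\dashrightarrow X$ and $X\dashrightarrow X$. For the same reason $\mu$ is commutative and associative on $X$, and $\mu(\iota(x),\mu(x,y))=y$.

Fact\,\ref{Weil} gives a connected commutative group $G$ and a birational map $\theta:X\dashrightarrow G$ carrying $\mu$ to the addition. Let $\rho:=\theta^{-1}$, and let $X_0\sub X$ be a dense open set on which $\theta$ is an open immersion. The set $U_0:=S^{-1}(X_0)$ is open and dense in $U$. The map $h:=\theta\circ S$ satisfies $h(u+v)=h(u)+h(v)$ whenever $u,v,u+v\in U_0$ are small.

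Fix a small $a\in U_0$. The map $u\mapsto h(a+u)-h(a)$ is holomorphic near $0$ and agrees there with $h$ on $U_0$. By continuity it is a local homomorphism, so it extends to a holomorphic homomorphism $\eps:\C^d\to G$. We have $S=\rho\circ\eps$ on $U_0$ near $0$. Therefore the image of $\eps$ is Zariski dense, $F(S)=\eps^*\C(G)$, and $\rho$ satisfies the first identity of \eqref{braid}. Since $\tau=1$ on $X$, the map $[\rho]$ is injective on a dense open set.

It remains to examine $\rho$ at $0$. Take a small $u$ with $\pm u\in U_0$. In the identity of rational maps $\rho(z+z')=\mu(\rho(z),\rho(z'))$, the right side is defined at $(\eps(u),-\eps(u))$, with value $\mu(S(u),S(-u))=1$. Hence $\rho$ is defined at $0$ and $\rho(0)=1$.
\end{proof}

\section{Modules}\label{smod}
In this section and the next, $\rho$ is a rational solution on a connected commutative algebraic group $G$. Its \emph{singular divisor} $\Sigma$ is the set of points where $[\rho]:G\dashrightarrow\PGL(V\ot V)$ is not defined. Thus $a\notin\Sigma$ if and only if $f\rho$ is defined and invertible at $a$ for some $f\in\C(G)$. As $G$ is smooth and $\PGL(V\ot V)$ is affine, $\Sigma$ is empty or of pure codimension one. Clearly $0\notin\Sigma$. The proof of Lemma\,\ref{AAT}(1) applies to $\rho$, so $\Sigma=-\Sigma$.

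A \emph{module} is a finite-dimensional vector space $M$ with a rational map
\[
L_M:G\dashrightarrow\Hom(V\ot M,M\ot V)
\]
whose general value is invertible. A \emph{morphism} $\varphi:M\to N$ is a linear map with $(\varphi\ot1)L_M=L_N(1\ot\varphi)$. A \emph{submodule} of $M$ is a subspace $Y$ such that $L_M(z)(V\ot Y)\sub Y\ot V$ for general $z$. This inclusion then holds wherever $L_M$ is defined, and it is an equality wherever $L_M$ is invertible.

In other words, the submodules are the subspaces invariant under the operators
\begin{equation}\label{coef}
M\to M:x\mapsto(1\ot\lambda)L_M(z)(v\ot x),\qquad v\in V,\ \lambda\in V^*.
\end{equation}
So quotients, kernels, images and simple modules behave as usual, and Schur's lemma and Burnside's theorem apply. If $M$ has a unique maximal proper submodule, we denote it by $\rad M$ and put $\hd M:=M/\rad M$.

The tensor product of modules is defined by $L_{M\ot N}:=(1\ot L_N)(L_M\ot1)$. It is associative, it is compatible with morphisms, submodules and quotients, and its unit is $\C$ with $L_\C=1$. For $a\in G$, let $V_a$ be the space $V$ with $L_{V_a}(z):=\rho(z-a)$. For a tuple $\ba=(a_1,\ldots,a_n)$, possibly empty, let $V_\ba:=V_{a_1}\ot\cdots\ot V_{a_n}$.

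\begin{lemma}\label{exchange}
If $f\in\C(G)$ and $f\rho$ is defined at $a-b$, then its value $\varphi$ there is a morphism $V_a\ot V_b\to V_b\ot V_a$.
\end{lemma}
\begin{proof}
Multiply \eqref{braid} by $f(u)$ and set $u=a-b$, $v=z-a$. We obtain $\varphi_1\rho_2(z-b)\rho_1(z-a)=\rho_2(z-a)\rho_1(z-b)\varphi_2$, which is the assertion.
\end{proof}

\begin{lemma}\label{open}
For each module $Q$, the set of $a\in G$ such that $V_a\ot Q$ is simple is Zariski open. The same holds for $Q\ot V_a$.
\end{lemma}
\begin{proof}
Suppose that $V_{a_0}\ot Q$ is simple. By Burnside's theorem, $\End(V\ot Q)$ is spanned by finitely many products of operators \eqref{coef}, taken at points $z$ where $\rho(z-a_0)$ and $L_Q(z)$ are defined. The corresponding products for $V_a\ot Q$ are regular functions of $a$ near $a_0$, so they still span on a Zariski neighbourhood of $a_0$. The other case is identical.
\end{proof}

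For $Y\sub M\ot N$, the \emph{left support} of $Y$ is the smallest subspace $M'$ with $Y\sub M'\ot N$. It is spanned by the contractions of $Y$ with $N^*$. The \emph{right support} $N'\sub N$ is defined in the same way.

\begin{lemma}\label{support}
Let $Y$ be a submodule of $M\ot N$. Then its supports $M'$ and $N'$ are submodules, and so is $N'':=\{x\in N\mid M\ot x\sub Y\}$.
\end{lemma}
\begin{proof}
At a general point of $G$ we have, inside $M\ot V\ot N$,
\[
T:=(L_M\ot1)(V\ot Y)=(1\ot L_N^{-1})(Y\ot V).
\]
The second expression gives $T\sub M'\ot V\ot N$. Contracting the first with $N^*$, we get $L_M(V\ot M')\sub M'\ot V$. The first expression gives $T\sub M\ot V\ot N'$. Contracting the second with $M^*$, we get $L_N^{-1}(N'\ot V)\sub V\ot N'$, which is an equality by dimension. Finally, the first expression gives $M\ot V\ot N''\sub T$. Hence $M\ot L_N(V\ot N'')\sub Y\ot V$, that is, $L_N(V\ot N'')\sub N''\ot V$.
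\end{proof}

We will need to move several factors across a module. For a tuple $\ba$ of length $n$ define $L_{\ba,M}(z):V^{\ot n}\ot M\to M\ot V^{\ot n}$ by
\[
L_{\ba,M}(z):=\big(L_M(z+a_1)\ot1^{\ot(n-1)}\big)\cdots\big(1^{\ot(n-1)}\ot L_M(z+a_n)\big).
\]
Directly from the definitions, for every submodule $Y\sub M$,
\begin{equation}\label{natural}
L_{\ba,M}(V^{\ot n}\ot Y)\sub Y\ot V^{\ot n},\qquad
L_{\ba,M\ot N}=(1\ot L_{\ba,N})(L_{\ba,M}\ot1).
\end{equation}
The map $L_{\ba,V_\bb}(z)$ is a product of the matrices $\rho(z+a_i-b_j)$ acting on adjacent factors. So, if no $a_i-b_j$ lies in $\Sigma$, a multiple of $L_{\ba,V_\bb}$ by a rational function is defined and invertible at $0$. By Lemma\,\ref{exchange}, its value is an isomorphism of modules
\[
\beta_{\ba,\bb}:V_\ba\ot V_\bb\to V_\bb\ot V_\ba ,
\]
which is well defined up to a nonzero scalar. We call $\ba$ \emph{nonsingular} if no $a_i-a_j$ lies in $\Sigma$. Repetitions are allowed, because $0\notin\Sigma$.

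Let $L$ be a rational matrix function on $G$ whose general value is invertible. An \emph{arc for $L$} is a holomorphic germ $\gamma:(\C,0)\to(G,0)$ such that $L$ is defined and invertible at $\gamma(t)$ for small $t\neq0$. Finitely many such $L$ always have a common arc. Writing $L(\gamma(t))=t^k(r+O(t))$ with $r\ne0$, we call $k$ the \emph{order} and $r$ the \emph{leading term} of $L$ along $\gamma$. Inclusions such as the one in \eqref{natural} pass to leading terms.

The next two propositions adapt \cite{KKKO1} and \cite[\S3.2]{KKKO2} to our modules.

\begin{proposition}\label{head}
Let $\ba$ be a nonsingular tuple.\\
$(1)$ The module $V_\ba$ is simple.\\
$(2)$ Let $N$ be simple, and let $r$ be the leading term of $L_{\ba,N}$ along a common arc for $L_{\ba,N}$ and $L_{\ba,V_\ba}$. Then $r$ vanishes on every proper submodule of $V_\ba\ot N$. In particular, $V_\ba\ot N$ has a unique maximal proper submodule.
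\end{proposition}
\begin{proof}
We first prove (2) assuming that $\beta_{\ba,\ba}$ is scalar. By \eqref{natural}, the leading term of $L_{\ba,V_\ba\ot N}$ is then a nonzero multiple of $1\ot r$. So a proper submodule $Y$ of $V_\ba\ot N$ satisfies
\[
V_\ba\ot r(Y)\sub Y\ot V_\ba\qquad\text{in }V_\ba\ot N\ot V_\ba .
\]
This says that $r(Y)\sub N''\ot V_\ba$, with $N''$ as in Lemma\,\ref{support}. Since $Y$ is proper, $N''$ is a proper submodule of $N$. Hence $N''=0$ and $r(Y)=0$. The sum of all proper submodules therefore lies in $\ker r$, so it is proper.

The assumption holds for tuples of length one, as $\rho(0)=1$. We deduce (1) by induction on the length, the empty tuple being trivial. Write $\ba=(a_1,\bb)$ and apply (2) to $a_1$ and $N=V_\bb$. The leading term is a multiple of $\beta_{a_1,\bb}$, so it is injective and $V_\ba$ is simple.

Finally, the tuple $(\ba,\ba)$ is nonsingular, so $V_\ba\ot V_\ba$ is simple by (1). By Schur's lemma, $\beta_{\ba,\ba}$ is always scalar.
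\end{proof}

\begin{cor}\label{reducible}
The module $V_a\ot V_b$ is simple if and only if $a-b\notin\Sigma$.
\end{cor}
\begin{proof}
If $a-b\notin\Sigma$, apply Proposition\,\ref{head}(1). Conversely, let $Z$ be a component of $\Sigma$. Dividing $\rho$ by an entry of least order along $Z$, we get a matrix which is defined and nonzero at a general point of $Z$. It is not invertible there, by the definition of $\Sigma$. By Lemma\,\ref{exchange}, $V_a\ot V_b$ is not simple for general $a\in b+Z$. By Lemma\,\ref{open}, the same holds for all $a\in b+Z$.
\end{proof}

\begin{proposition}\label{saturation}
Let $N$ be a simple module and let $a\in G$.\\
$(1)$ For some $n\ge0$, $V_a^{\ot n}\ot N$ has a simple quotient $Q$ with $V_a\ot Q$ simple.\\
$(2)$ For some $n\ge0$, $N\ot V_a^{\ot n}$ has a simple quotient $Q$ with $Q\ot V_a$ simple.
\end{proposition}
\begin{proof}
Fix an arc for $L_{a,N}$. Since $\rho(0)=1$, it is also an arc for $L_{a,Q}$ whenever $Q$ is a nonzero quotient of $V_a\ot N$ or of $N\ot V_a$. Let $k,k'$ be the orders and $r,r'$ the leading terms of $L_{a,N}$ and $L_{a,N}^{-1}$. The integer $\delta(N):=-k-k'$ is nonnegative, because the product of these matrices is $1$.

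(1) Suppose that $M:=V_a\ot N$ is not simple, and let $Q=M/Y$ be a simple quotient, so that $Y\neq0$. It suffices to show that $\delta(Q)<\delta(N)$, for we can then replace $N$ by $Q$ and use induction.

The matrices $L_{a,M}$ and $L_{a,M}^{-1}$ have orders $k$ and $k'$, and the leading term of the latter is $1\ot r'$, where $r':N\ot V\to V\ot N=M$. From $(1\ot r')(Y\ot V)\sub V\ot Y$ we get
\[
Y\ot V\sub V\ot(r')^{-1}(Y).
\]
By Lemma\,\ref{support}, the right support of $Y$ is $N$. Contracting the first factor, we obtain $N\ot V\sub(r')^{-1}(Y)$. Thus the image of $1\ot r'$ lies in $V\ot Y$, and $1\ot r'$ induces the zero map $Q\ot V\to V\ot Q$. So $L_{a,Q}^{-1}$ has order greater than $k'$, while $L_{a,Q}$ has order at least $k$. Hence $\delta(Q)<\delta(N)$.

(2) Argue in the same way with $M:=N\ot V_a$. Now the leading term of $L_{a,M}$ is $r\ot1$, and $V\ot Y\sub r^{-1}(Y)\ot V$. The left support of $Y$ is $N$, so the image of $r$ lies in $Y$. Hence $L_{a,Q}$ has order greater than $k$, while its inverse has order at least $k'$.
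\end{proof}

\section{The singular divisor}\label{sdiv}
The following result takes the place of the classical statement that the poles form a group.

\begin{theorem}\label{cosets}
Every irreducible component of $\Sigma$ is a coset of a connected algebraic subgroup of $G$ of codimension one.
\end{theorem}
\begin{proof}
Let $Z$ be a component and fix $c\in Z$. We will prove that
\begin{equation}\label{goal}
c-Z+Z\sub\Sigma .
\end{equation}
This is enough. Indeed, the Zariski closure of $c-Z+Z$ is irreducible and contains $Z$, so by \eqref{goal} it equals $Z$. Then $H:=Z-c$ satisfies $H-H\sub H$, so it is a subgroup.

\smallskip
\emph{Step} 1. We choose four modules. For each $m\geq0$ the module $V_0^{\ot m}$ is simple. By Propositions\,\ref{head} and \ref{saturation}(1), there is $n(m)$ such that
\[
Q_m:=\hd\big(V_c^{\ot n(m)}\ot V_0^{\ot m}\big)
\]
has $V_c\ot Q_m$ simple. Let $Z'$ be the set of $a\in Z$ such that $a-c\notin\Sigma$ and $V_a\ot Q_m$ is simple for all $m$. By Lemma\,\ref{open}, $Z'$ is a countable intersection of Zariski open subsets of $Z$, each containing $c$. By Baire's theorem it is dense in $Z$.

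Fix $a\in Z'$. By Propositions\,\ref{head} and \ref{saturation}(2), there is $m$ such that $Q:=\hd(V_a\ot V_0^{\ot m})$ has $Q\ot V_0$ simple. The points $b\in a-Z$ such that $b\notin\Sigma$ and $Q\ot V_b$ is simple form a Zariski open subset of $a-Z$. This subset contains $0$, so it is dense. Fix $b$ in it. We claim that $c-b\in\Sigma$. Letting first $b$ and then $a$ vary, the claim gives \eqref{goal}.

Suppose that $c-b\notin\Sigma$, and put
\[
A:=V_a,\qquad B:=V_b,\qquad C:=V_c^{\ot n(m)},\qquad D:=V_0^{\ot m}.
\]
We index the isomorphisms $\beta$ by these modules instead of the corresponding tuples. Since $a-c$, $b$ and $c-b$ lie outside $\Sigma=-\Sigma$, the maps $\beta_{C,A}$, $\beta_{B,D}$, $\beta_{C,B}$ and $\beta_{B,C}$ are defined. By Proposition\,\ref{head}, so are
\[
J:=\rad(A\ot B),\qquad I:=\rad(A\ot D),\qquad K:=\rad(C\ot D).
\]
As $a-b\in Z$, Corollary\,\ref{reducible} gives $J\neq0$.

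\smallskip
\emph{Step} 2. We compare $J$ with $K$ through $I$. The module $D\ot B$ is simple, so $A\ot D\ot B$ has a unique maximal proper submodule. That submodule is $I\ot B$, because the quotient by $I\ot B$ is the simple module $Q\ot V_b$. Therefore
\[
(1_A\ot\beta_{B,D})(J\ot D)\sub I\ot B ,
\]
the left side being a proper submodule.

Similarly, the tuple $(a,c,\ldots,c)$ is nonsingular and $D$ is simple, so $A\ot C\ot D$ has a unique maximal proper submodule. That submodule is $A\ot K$, because the quotient by $A\ot K$ is the simple module $V_a\ot Q_m$. Therefore
\[
(\beta_{C,A}\ot1_D)(C\ot I)\sub A\ot K .
\]
Combining the two inclusions, we have in $A\ot C\ot D\ot B$
\begin{equation}\label{incl}
(\beta_{C,A}\ot\beta_{B,D})(C\ot J\ot D)\sub A\ot K\ot B .
\end{equation}

\emph{Step} 3. We now place $J$ and $K$ on disjoint factors. By \eqref{natural}, the isomorphism $(1_A\ot\beta_{C,B})(\beta_{C,A}\ot1_B)$ maps $C\ot J$ onto $J\ot C$. As $C\ot B$ is simple, $\beta_{C,B}^{-1}$ is a scalar multiple of $\beta_{B,C}$. Hence
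\[
(\beta_{C,A}\ot1_B)(C\ot J)=(1_A\ot\beta_{B,C})(J\ot C).
\]
So the left side of \eqref{incl} equals $(1_A\ot\Theta)(J\ot C\ot D)$, where
\[
\Theta:=(1_C\ot\beta_{B,D})(\beta_{B,C}\ot1_D):B\ot C\ot D\to C\ot D\ot B .
\]
By \eqref{natural} again, the isomorphism $\Theta$ maps $B\ot K$ onto $K\ot B$. So the right side of \eqref{incl} equals $(1_A\ot\Theta)(A\ot B\ot K)$. Cancelling $1_A\ot\Theta$, we get
\[
J\ot(C\ot D)\sub(A\ot B)\ot K .
\]
This is impossible, since $J\neq0$ and $K\neq C\ot D$. The claim follows.
\end{proof}

To draw conclusions about $G$ we use the structure theorems of Chevalley and Rosenlicht.

\begin{fact}[{see \cite[Thms.\,1 and 2]{Brion}}]\label{structure}
Let $G$ be a connected commutative algebraic group.\\
$(1)$ $G$ has a largest connected affine subgroup $\Gaff$, and $G/\Gaff$ is an abelian variety, which we call the \emph{abelian quotient} of $G$.\\
$(2)$ $G$ has a connected subgroup $N$ such that $G/N$ is affine and every regular function on $N$ is constant.
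\end{fact}

\begin{cor}\label{elliptic}
If $[\rho]$ is injective on a dense Zariski open set, then the abelian quotient of $G$ is isogenous to a product of elliptic curves.
\end{cor}
\begin{proof}
Let $H_1,\ldots,H_s$ be the subgroups given by Theorem\,\ref{cosets}, and let $H$ be the identity component of their intersection (so $H=G$ if $s=0$). Then $\Sigma+H=\Sigma$. Let $N\sub H$ be given by Fact\,\ref{structure}(2) applied to $H$, and let $O\sub G\setminus\Sigma$ be a dense open set on which $[\rho]$ is injective. For $g\in O$, the map $[\rho]$ is a morphism from $g+N$ to an affine variety, so it is constant. Thus the dense open subset $O\cap(g+N)$ of $g+N$ is a point. Hence $N=0$ and $H$ is affine.

Each $G/H_i$ is $\Ga$, $\Gm$ or an elliptic curve. Let $p$ be the natural map from $G$ to the product of those $G/H_i$ which are elliptic curves. The group $\ker p$ maps to the product of the remaining $G/H_i$, with affine kernel $\bigcap_iH_i$. So $\ker p$ is affine. It contains $\Gaff$, which is therefore its identity component. Hence $G/\Gaff$ is isogenous to $p(G)$, an abelian subvariety of a product of elliptic curves, and Poincar\'e's reducibility theorem finishes the proof.
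\end{proof}

\section{Fields of weights}\label{sweights}
For a lattice $\Lambda\sub\C$, let $\wp$, $\zeta$ and $\sigma$ be its Weierstrass functions, and let $\eta(\omega):=\zeta(x+\omega)-\zeta(x)$ for $\omega\in\Lambda$. For $c\in\C$ put
\[
\Phi_c(x):=\sigma(x+c)/\sigma(x),\qquad\text{so that}\qquad\Phi_c(x+\omega)=e^{c\eta(\omega)}\Phi_c(x).
\]
Let $\CE_d$ be the field of meromorphic functions on $\C^d$ generated over $\C$ by
\[
\ell,\quad e^\ell,\quad\wp\circ\ell,\quad\wp'\circ\ell,\quad\zeta\circ\ell,\quad\Phi_c\circ\ell ,
\]
for all nonzero linear forms $\ell$, all lattices $\Lambda$ and all $c\in\C$. The field $\CE_1$ contains every elliptic function. It is stable under translations, since $\zeta(x+a)-\zeta(x)$ is elliptic and $\Phi_c(x+a)=\Phi_{c+a}(x)/\Phi_a(x)$.

The next lemma is classical in substance. We include the proof.

\begin{lemma}\label{functions}
Let $G$ be a connected commutative algebraic group whose abelian quotient is isogenous to a product of elliptic curves. Let $\eps:\C^d\to G$ be a holomorphic homomorphism, and let $f\in\C(G)$ be defined at some point of its image. Then $f\circ\eps\in\CE_d$.
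\end{lemma}
\begin{proof}
Call a connected commutative group \emph{good} if the conclusion holds for all $\eps$ and $f$. Products of good groups are good, because a local ring of a product is a localisation of the tensor product of local rings of the factors. Connected subgroups of good groups are good, because regular germs extend. Quotients of good groups are good, because $\eps$ lifts. Clearly $\Ga$ and $\Gm$ are good.

Let $G$ be an extension of $E=\C/\Lambda$ by $\Ga$ or $\Gm$. The torsor $G\to E$ is Zariski locally trivial, so $\C(G)=\C(E)(t)$ for an equivariant fibre coordinate $t$. In suitable linear coordinates $(x,y)$ on the Lie algebra, the map to $E$ is given by $x$, and $t=y+h(x)$ or $t=e^yh(x)$ with $h$ meromorphic. Moreover, $h(x+\omega)-h(x)$, respectively $h(x+\omega)/h(x)$, is constant for each $\omega\in\Lambda$. By Legendre's relation, every homomorphism $\Lambda\to\C$ has the form $\omega\mapsto\alpha\omega+c\eta(\omega)$. So $h-\alpha x-c\zeta$, respectively $h/(e^{\alpha x}\Phi_c)$, is elliptic for some $\alpha$ and $c$. Thus $h\in\CE_1$.

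The local ring at a general point of this $G$ is a localisation of $\C[\wp,\wp',t]$. Hence the local ring at any point is a localisation of the algebra generated by a common translate of these three functions. As $\CE_1$ is stable under translations, $G$ is good. In particular, so is its quotient $E$.

Now recall that $\Gaff$ is always a product of copies of $\Ga$ and $\Gm$. If $G/\Gaff$ is an elliptic curve $E$ and $\Gaff\neq0$, then dividing $G$ by the kernels of the coordinates of $\Gaff$ embeds $G$ in a product of extensions of the kind just treated. So $G$ is good. In general, $G/\Gaff$ is a sum of elliptic curves. Then $G$ is a quotient of the product of $\Gaff$ and the preimages of these curves, so it is good.
\end{proof}

\begin{theorem}\label{main}
Let $S$ be a normalised regular solution in $d$ variables.\\
$(1)$ $F(S)=\eps^*\C(G)$, where $G$ is a connected commutative algebraic group whose abelian quotient is isogenous to a product of elliptic curves, and $\eps:\C^d\to G$ is a holomorphic homomorphism with Zariski dense image.\\
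$(2)$ $S$ extends meromorphically to $\C^d$, and its entries belong to $\CE_d$.\\
$(3)$ The points of $\C^d$ near which $S$ does not induce a holomorphic map to $\PGL(V\ot V)$ form a finite union of sets $\ell^{-1}(c+\Gamma)$, where $\ell$ is a nonzero linear form, $c\in\C$ and $\Gamma$ is a discrete subgroup of $\C$.
\end{theorem}
\begin{proof}
Take $G$, $\eps$ and $\rho$ from Proposition\,\ref{group}. Then (1) follows from Corollary\,\ref{elliptic}, and (2) from Lemma\,\ref{functions}.

The set in (3) is contained in $\eps^{-1}(\Sigma)$. Conversely, let $u$ lie outside that set, and put $a:=\eps(u)$. As $\eps$ has Zariski dense image, $t\mapsto\eps(t\xi)$ is an arc for $L_{a,V_0}(z)=\rho(z+a)$ for a suitable $\xi\in\C^d$. It is also an arc for $L_{a,V_a}=\rho$. The leading term of $L_{a,V_0}$ along it is invertible, by the choice of $u$. By Proposition\,\ref{head}(2), $V_a\ot V_0$ is simple, so $a\notin\Sigma$ by Corollary\,\ref{reducible}.

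The set in (3) is therefore $\eps^{-1}(\Sigma)$. By Theorem\,\ref{cosets}, each component of $\Sigma$ is a fibre of a homomorphism from $G$ onto a one-dimensional group $\C/\Gamma$. The composite of this homomorphism with $\eps$ is induced by a nonzero linear form.
\end{proof}

In particular, theta functions of a simple abelian variety of dimension at least two give no regular solutions, even after restriction to a line.

\begin{cor}\label{simple}
Let $\CA$ be an abelian variety which contains no elliptic curve, and let $\alpha:\C^d\to\CA$ be a holomorphic homomorphism with Zariski dense image. If $S$ is a regular solution and $F(S)\sub\alpha^*\C(\CA)$, then $S$ is scalar.
\end{cor}
\begin{proof}
Normalise $S$, and take $G$ and $\eps$ as in Theorem\,\ref{main}. The Zariski closure of the image of $(\alpha,\eps)$ is a connected subgroup of $\CA\times G$. By hypothesis, its projection to $\CA$ is birational, hence an isomorphism. So $G$ is a quotient of $\CA$, and thus an abelian variety which contains no elliptic curve. By Theorem\,\ref{main}(1), $G$ is trivial.
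\end{proof}

Our last aim is to show that $\CE_d$ cannot be replaced by a smaller field.

\begin{theorem}\label{converse}
Every finite subset of $\CE_d$ is contained in $F(S)$ for some regular solution $S$. Hence $\CE_d$ is the union of the fields of weights of all regular solutions in $d$ variables.
\end{theorem}
\begin{proof}
Regular solutions $S$ on $V$ and $S'$ on $V'$ have a tensor product, which is a regular solution on $V\ot V'$ whose field of weights contains $F(S)$ and $F(S')$. Linear substitutions also preserve regular solutions. So it suffices to obtain each generator, with $d=1$ and $\ell(u)=u$. For every $X\in\End(V)$, the map $S(u)=e^{uX}\ot1$ is a regular solution, and this accounts for $u$ and $e^u$. If $c\in\Lambda$ then $\Phi_c$ is a multiple of an exponential. So fix $\Lambda$ and $c\notin\Lambda$, and write $\Phi:=\Phi_c$.

\smallskip
\emph{Step} 1. For $w=1$ and $w=2$, define $\chi:\Lambda\to\mathrm{GL}_w(\C)$ by
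\[
\chi(\omega):=e^{c\eta(\omega)}\qquad\text{and}\qquad
\chi(\omega):=e^{c\eta(\omega)}\begin{pmatrix}1&\eta(\omega)\\0&1\end{pmatrix},
\]
respectively. For an effective divisor $\Delta$ on $\C/\Lambda$, let $\CM(\Delta)$ be the space of meromorphic maps $f$ from $\C$ to $\C^w$ which satisfy $f(x+\omega)=\chi(\omega)f(x)$ and have poles bounded by $\Delta$. For $w=1$, the factor $\chi$ defines the line bundle of the divisor $(-c)-(0)$ of $\Phi$, which is nontrivial of degree zero. For $w=2$, it defines an extension of this bundle by itself. By the Riemann--Roch theorem, $\CM(0)=0$ and $\dim\CM(\Delta)=w\deg\Delta$.

Put $U:=\CM(2(0))$ and $f_a(x):=f(x-a)$. For $a_1,\ldots,a_k$ in a small disc about $0$, define
\begin{align*}
T(a_1,\ldots,a_k):U^k&\to\CM\big(2(a_1)+\cdots+2(a_k)\big),\\
(f^1,\ldots,f^k)&\mapsto\sum_{j=1}^k\wp_{a_1}\cdots\wp_{a_{j-1}}f^j_{a_j}.
\end{align*}
This map is injective. Indeed, an element of its kernel satisfies $f^1_{a_1}=-\wp_{a_1}g$, where $g=T(a_2,\ldots,a_k)(f^2,\ldots,f^k)$. Modulo $\Lambda$, the map $g$ can have poles only at $a_2,\ldots,a_k$. It has none there, because $f^1/\wp$ is holomorphic on a fixed neighbourhood of $0$ free of zeros of $\wp$. So $g\in\CM(0)=0$, whence $f^1=0$, and we conclude by induction. By dimension, $T(a_1,\ldots,a_k)$ is bijective.

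\smallskip
\emph{Step} 2. Let $\psi(u):=T(0,u)^{-1}T(u,0)\in\mathrm{GL}(U\oplus U)$, so that $\psi(0)=1$. Evaluating at finitely many points $x\notin\Lambda$ which separate the elements of $\CM(4(0))$, and using Cramer's rule, we see that $\psi$ is holomorphic near $0$. By translation, $T(a,b)=T(b,a)\psi(a-b)$. With $\psi_1:=\psi\oplus1$ and $\psi_2:=1\oplus\psi$, it follows that
\[
T(a_1,a_2,a_3)=T(a_2,a_1,a_3)\psi_1(a_1-a_2)=T(a_1,a_3,a_2)\psi_2(a_2-a_3).
\]
Compute $T(a_3,a_2,a_1)^{-1}T(a_1,a_2,a_3)$ along the two sequences of three adjacent transpositions. With $u=a_2-a_3$ and $v=a_1-a_2$, this gives
\[
\psi_1(u)\psi_2(u+v)\psi_1(v)=\psi_2(v)\psi_1(u+v)\psi_2(u).
\]
Let $V:=\bigwedge U$ be the exterior algebra of $U$. The exterior product identifies $V^{\ot k}$ with $\bigwedge(U^k)$. If $S:=\bigwedge\psi$, then $S_i=\bigwedge\psi_i$ for $i=1,2$. So $S$ is a regular solution. It acts as $1$ in degree zero and as $\psi$ in degree one, so $F(S)$ contains the entries of $\psi$.

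\smallskip
\emph{Step} 3. For $f\in U$ let $[f]\in\C^w$ be the coefficient of $x^{-2}$ at $0$. Fix $f,g\in U$ and let $(\tilde f,\tilde g):=\psi(u)(f,g)$. By definition,
\[
f(x-u)+\wp(x-u)g(x)=\tilde f(x)+\wp(x)\tilde g(x-u).
\]
For small $u\neq0$, the coefficients of $(x-u)^{-2}$ give
\[
[f]+g(u)=\wp(u)[\tilde g].
\]
The coordinates of $[\tilde g]$, as functions of $u$, lie in $F(S)$. Taking $g=0$ and $[f]\ne0$, we get $\wp\in F(S)$. Taking then $f=0$, we see that $F(S)$ contains the coordinates of every $g\in U$.

For $w=1$ we have $\Phi\in U$, so $\Phi\in F(S)$. For $w=2$ the space $U$ contains $(\zeta\Phi,\Phi)$ and $(\Phi',0)$. So in this case $F(S)$ contains $\wp$, $\Phi$, $\zeta$ and
\[
\frac{\Phi'(u)}{\Phi(u)}=\zeta(u+c)-\zeta(u)=\zeta(c)+\frac12\,\frac{\wp'(u)-\wp'(c)}{\wp(u)-\wp(c)},
\]
and hence also $\wp'$.
\end{proof}

\begin{cor}\label{notrich}
There is a regular solution in one variable, with $\dim V=4$, whose field of weights is not contained in the field generated by $u$, all the exponentials $e^{\lambda u}$ and all the elliptic functions.
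\end{cor}
\begin{proof}
Take the solution constructed above with $w=1$, where no positive integer multiple of $c$ lies in $\Lambda$. Then $\dim V=4$ and $\Phi\in F(S)$. Suppose that $\Phi$ belongs to the field in the statement. Then $\Phi=f\circ\eps$, where $\eps$ is a homomorphism from $\C$ to a product of one-dimensional groups, $G$ is the Zariski closure of its image and $f\in\C(G)$. We may assume that $E=\C/\Lambda$ is one of the factors and that $p\circ\eps$ is the natural map, where $p:G\to E$ is the projection.

The function $\kappa(u,v):=\Phi(u+v)/(\Phi(u)\Phi(v))$ is rational on $E\times E$. By density,
\[
f(g+g')=f(g)f(g')\,\kappa(p(g),p(g')).
\]
The kernel of the projection of $G$ to the affine factors is complete and has affine quotient, so $p$ maps it onto $E$. By Poincar\'e's theorem, it contains an elliptic curve which maps onto $E$. Thus there is a holomorphic homomorphism $j:\C\to G$ such that $p\circ j$ is the natural map and $\Lambda':=\ker j$ has finite index in $\Lambda$.

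For general $g\in G$ choose $x\in\C$ over $p(g)$, and put $h_g(u):=f(g+j(u))/\Phi(x+u)$. With compatible choices of these lifts, $h_{g+g'}(u+v)=h_g(u)h_{g'}(v)$. So $h_g$ has constant logarithmic derivative, and hence no zeros or poles. Therefore $\Phi(x+u)$ has the divisor of an elliptic function for $\Lambda'$. By Abel's theorem, $[\Lambda:\Lambda']\,c\in\Lambda'$, which contradicts the choice of $c$.
\end{proof}

\end{document}
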